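\documentclass[11pt]{article}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath,enumerate,a4,latexsym}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\rec}{\operatorname{rec}}
\newcommand{\aff}{\operatorname{aff}}
\newcommand{\relint}{\operatorname{relint}}
\newcommand{\lin}[1]{\langle #1\rangle}
\newcommand{\sm}{\setminus}
\newcommand{\tO}{\widetilde O}

\newtheorem{thm}{Theorem}
\newtheorem{Prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Obs}[thm]{Observation}
\newtheorem{cl}{Claim}

\newenvironment{proof}{\begin{trivlist}\item[]{\em Proof.}}{\hspace*{\stretch{1}}$\Box$\end{trivlist}}
\newenvironment{cpf}{\begin{trivlist}\item[]{\em Proof.}}{\hspace*{\stretch{1}}$\diamond$\end{trivlist}}

\title{The Chv\'atal--Gomory rank and its reverse,\\ up to a polynomial in the dimension}
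\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The reverse Chv\'atal--Gomory rank $r^*(P)$ of an integral polyhedron $P\subseteq\R^n$ is the supremum of the ranks of its relaxations. Conforti, Del Pia, Di Summa, Faenza and Grappe characterized when it is infinite. We determine $r^*(P)$ for every $P$, and also the rank of every single rational polyhedron, up to a factor polynomial in $n$. Both are governed by the largest lattice length of a segment sticking out of the integer hull. In particular, the rank of a rational polyhedron without integer points is polynomial in $n$, and the rank of $\{x:Ax\le b\}$ is at most a polynomial in $n$ times the largest subdeterminant of $A$. The previous bounds were exponential in $n$.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $Q\subseteq\R^n$ be a rational polyhedron and let $Q_I=\conv(Q\cap\Z^n)$ be its \emph{integer hull}. If $c\in\Z^n$ and $cx\le\delta$ holds on $Q$, then the \emph{Chv\'atal--Gomory (CG) inequality} $cx\le\lfloor\delta\rfloor$ holds on $Q_I$. Adding all these inequalities to $Q$ gives the \emph{CG closure} $Q'$. We write $Q^{(t)}$ for the result of $t$ such \emph{rounds}. Schrijver~\cite{sch80} proved that every $Q^{(t)}$ is a rational polyhedron and that $Q^{(t)}=Q_I$ for some $t$. The least such $t$ is the \emph{CG rank} $r(Q)$. If $P$ is an integral polyhedron, the rational polyhedra $Q$ with $Q_I=P$ are its \emph{relaxations}, and its \emph{reverse CG rank} is
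\[r^*(P)=\sup\{r(Q):Q\mbox{ is a relaxation of }P\}.\]

This parameter is due to Conforti, Del Pia, Di Summa, Faenza and Grappe~\cite{rev}. Their main theorem says that $r^*(P)=+\infty$ exactly when $P\ne\emptyset$ and, for some $v\in\Z^n\sm\rec(P)$, the relative interior of $P+\lin v$ has no integer point. Here $\rec(P)$ is the recession cone of $P$ and $\lin v$ is the line spanned by $v$. The proof is by compactness and does not estimate $r^*(P)$ when it is finite, although upper bounds for two classes of polyhedra are given in~\cite[Section 4]{rev}. Averkov et al.~\cite{aff} bounded the number of rounds needed to reach the affine hull of $P$, and the qualitative question for split cuts was answered in~\cite{split}.

The rank itself is best understood for polytopes in $[0,1]^n$. Eisenbrand and Schulz~\cite{EiSc} proved the upper bound $O(n^2\log n)$, Rothvo\ss{} and Sanit\`a~\cite{RoSa} found examples of rank $\Omega(n^2)$, and Del Pia~\cite{DP} recently closed the gap with the bound $O(n^2)$. Outside the cube, the best general bounds we know of are exponential in $n$. Cook, Coullard and Tur\'an~\cite{CCT} showed that $r(Q)\le n^{O(n)}$ if $Q_I=\emptyset$. This bound enters those of~\cite{aff,rev}, as well as the bound in terms of subdeterminants of Cook, Gerards, Schrijver and Tardos~\cite{CGST} (see also~\cite{EiRo}). For the stronger split closure, Bhardwaj and Narayanan~\cite{BN} have obtained a bound that is polynomial in the encoding length of $Q$.

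\medskip

{\bf Our contribution.} We give a quantitative form of the theorem of~\cite{rev}, valid for all integral polyhedra and also for each relaxation separately. If $v\in\Z^n$ is primitive and $t>0$, the segment $[p,p+tv]$ has \emph{lattice length} $t$. The point $p$ need not be integer. We call this segment a \emph{spike} of $P$ if its intersection with $P$ is $\{p\}$. We use two parameters, both equal to $0$ when no spike qualifies.
\begin{itemize}
\item For an integral polyhedron $P$, let $\sigma^*(P)$ be the supremum of the lattice lengths of the spikes $[p,x]$ of $P$, with $x$ rational, such that $\conv(P\cup\{x\})+\rec(P)$ has no integer point outside $P$.
\item For a rational polyhedron $Q$, let $\sigma(Q)$ be the supremum of the lattice lengths of the spikes of $Q_I$ contained in $Q$.
\end{itemize}
By a lemma of Chv\'atal, Cook and Hartmann~\cite{CCH}, a long spike forces a large rank. Our main result is that, up to a polynomial in the dimension, nothing else does. The notation $\tO(\cdot)$ hides a factor $O(\log^C(2n))$, with $C$ an absolute constant.

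\begin{thm}\label{th:main}
There is a function $\kappa(n)=\tO(n^6)$ such that the following hold.
\begin{enumerate}[\upshape(i)]
\item For every integral polyhedron $P\subseteq\R^n$,
\[\sigma^*(P)\le r^*(P)\le\kappa(n)\,(\sigma^*(P)+1).\]
\item For every rational polyhedron $Q\subseteq\R^n$,
\[\sigma(Q)\le r(Q)\le\kappa(n)\,(\sigma(Q)+1).\]
\end{enumerate}
\end{thm}

The polyhedra need not be bounded or full-dimensional. The polytopes of~\cite{RoSa} have $\sigma\le1$, so the factor in (ii) must be $\Omega(n^2)$. We do not determine the best exponent. When there are no integer points we prove a sharper estimate, which replaces the bound of~\cite{CCT} by a polynomial.

\begin{thm}\label{th:empty}
Every rational polyhedron $Q\subseteq\R^n$ with $Q\cap\Z^n=\emptyset$ has CG rank $O(n^4\log^6(2n))$.
\end{thm}

Two examples may help. If $P+\lin v$ has no integer point in its relative interior and $v\in\Z^n\sm\rec(P)$, then the relaxations built in~\cite{rev} have arbitrarily long spikes in direction $v$. This is the case $\sigma^*(P)=+\infty$ of Theorem~\ref{th:main}. Next, take $P=[0,1]^2\times[-1,0]$ and its relaxation $Q=\conv(P\cup\{(1/2,m,m^2)\})$, with $m$ a positive integer. The facet inequality $x_3\le0$ is violated by $m^2$, so the bound in terms of violations~\cite[Lemma 3]{rev} is of order $m^2$. However, in the integer coordinates $(x_1,x_2,x_3-mx_2)$ the polytope $Q$ fits in a cube of side $m+1$. It also contains a spike of lattice length $m$, from $(1/2,0,0)$ in direction $(0,1,m)$. Hence $m\le\sigma(Q)\le m+1$ and $r(Q)=\Theta(m)$.

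Theorem~\ref{th:main} has several consequences. If an integral polytope has finite reverse CG rank and at most $k$ collinear integer points in its relative interior, then $r^*\le2^{2^{O(n)}}(k+1)$. Both the linear growth in $k$ and the doubly exponential growth in $n$ are necessary. Polytopes in $[0,\ell]^n$, $\ell\ge1$, have rank $\tO(n^6\ell)$. If the subdeterminants of an integer matrix $A$ are at most $\Delta$ in absolute value, then $\{x:Ax\le b\}$ has rank $\tO(n^7\Delta)$. In fixed dimension, the CG rank can be approximated within a constant factor in polynomial time.

The proof has three ingredients. The first is a potential argument that replaces the recursion on faces of~\cite{CCT}, while keeping its use of the Flatness Theorem. (A different convex potential, for split cuts, appears in~\cite{BN}.) The second is to derive an inequality through a chain of integer approximations of its normal vector. This technique is from~\cite{EiSc}, and the idea of choosing the chain by simultaneous Diophantine approximation was suggested in~\cite{RoSa} and carried out for the cube in~\cite{DP}. We use a local version of it. The third is an induction on the dimension of the wide convex subsets of $Q\sm Q_I$, which brings in the spikes.

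\smallskip

Section~\ref{sec:def} collects notation and auxiliary lemmas. In Section~\ref{sec:empty} we bound the number of rounds needed for one inequality and prove Theorem~\ref{th:empty}. Section~\ref{sec:main} contains the proof of Theorem~\ref{th:main}. Polytopes with finite reverse CG rank are treated in Section~\ref{sec:finite}, and subdeterminants and algorithms in Section~\ref{sec:ext}.

\section{Definitions and tools}\label{sec:def}

For a non-empty set $S$ we write $h_S(c)=\sup\{cx:x\in S\}$. The \emph{width} of $S$ along $c$ is $h_S(c)+h_S(-c)$. The \emph{lattice diameter} of a convex set is the supremum of the lattice lengths of the segments it contains. A rational polyhedron with finite lattice diameter has no non-zero rational recession direction, so it is bounded.

A \emph{lattice projection} is a linear map $\pi:\R^n\to\R^m$ with $\pi(\Z^n)=\Z^m$. Every rational linear subspace is the kernel of a lattice projection. Such a map sends rational polyhedra to rational polyhedra and integral polyhedra to integral polyhedra. For $c\in\Z^m$, the function $x\mapsto c\,\pi(x)$ has integer coefficients.

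\subsection*{Spikes and the CG closure}

\begin{Obs}\label{obs:spike}
Let $P$ be given by finitely many inequalities, and let $p\in P$, $v\in\Z^n\sm\{0\}$ and $t>0$. Then $[p,p+tv]$ is a spike of $P$ if and only if one of the inequalities $cx\le\delta$ satisfies $cp=\delta$ and $cv>0$.
\end{Obs}

The next lemma is~\cite[Lemma 5]{rev}, where it is deduced from~\cite{CCH}. For the one after it, see~\cite[p.~340]{sch}.

\begin{lem}\label{lem:lower}
If a rational polyhedron $Q$ contains a spike of $Q_I$ of lattice length $t$, then $r(Q)\ge t$.
\end{lem}

\begin{lem}\label{lem:face}
If $F$ is a face of a rational polyhedron $Q$, then $F'=F\cap Q'$.
\end{lem}

\subsection*{Geometry of numbers}

We need the Flatness Theorem with the bound of Reis and Rothvoss~\cite{RR}. Its standard extension from convex bodies to rational polyhedra is discussed in~\cite[Section 2.1]{aff}. The recent improvement in~\cite{LRR} would only change our logarithmic factors.

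\begin{thm}\label{th:flat}
There is $\omega=\omega(n)=O(n\log^2(2n))$, $\omega\ge1$, with the following property. If $1\le m\le n$ and $S\subseteq\R^m$ is a convex body or a non-empty rational polyhedron with $S\cap\Z^m=\emptyset$, then $S$ has width at most $\omega$ along some primitive integer vector.
\end{thm}

\begin{lem}\label{lem:norm}
Let $1\le m\le n$ and $M>0$, and let $W\subseteq\R^m$ be a non-empty polytope of lattice diameter at most $M$. Then there is a norm $\|\cdot\|$ on $\R^m$ such that
\begin{enumerate}[\upshape(a)]
\item $|e(y-y')|\le\|e\|$ for all $e\in\R^m$ and $y,y'\in W$;
\item every point of $\R^m$ is within distance $\omega M$ of $\Z^m$ in this norm.
\end{enumerate}
\end{lem}

\begin{proof}
The compact set $W-W$ contains no non-zero point of $2M\Z^m$. The same holds for the sum $K$ of $W-W$ and a small Euclidean ball centered at the origin. The norm $\|e\|=h_K(e)$ satisfies (a), and its dual norm $\|\cdot\|_K$ has unit ball $K$. For $v\in\Z^m\sm\{0\}$ we have $\|v\|_K>1/(2M)$, so a $\|\cdot\|$-ball of radius $\omega M$ has width $2\omega M\|v\|_K>\omega$ along $v$. By Theorem~\ref{th:flat}, every such ball contains an integer point.
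\end{proof}

The following form of Dirichlet's pigeonhole argument approximates a direction at all scales with a bounded total error.

\begin{lem}\label{lem:scales}
Let $\|\cdot\|$ be a norm in which every point of $\R^m$ is within distance $\mu$ of $\Z^m$, and let $c\in\R^m$. For $i\ge1$ define
\[\varepsilon_i=\min\left\{\|a-\lambda c\|:\ a\in\Z^m,\ \tfrac12\,3^{-i}\le\lambda\le\tfrac32\,3^{-i}\right\}.\]
Then $\varepsilon_i\le\mu$ for every $i$, and $\sum_{i\ge1}\varepsilon_i\le4m\mu$.
\end{lem}

\begin{proof}
The first assertion is clear. Fix $0<\varepsilon<\mu$ and a finite set $I$ of indices with $\varepsilon_i>\varepsilon$. For $J\subseteq I$ put $\lambda_J=\sum_{i\in J}3^{-i}$. If $J\ne J'$ and $i$ is the least index in their symmetric difference, then $\frac123^{-i}\le|\lambda_J-\lambda_{J'}|\le\frac323^{-i}$. Hence the $2^{|I|}$ points $\lambda_Jc$ are pairwise more than $\varepsilon$ apart modulo $\Z^m$.

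Translate each of them by an integer vector to a point of norm at most $\mu$. The balls of radius $\varepsilon/2$ around the new points are disjoint and lie in a ball of radius $\mu+\varepsilon/2$. Comparing volumes gives $2^{|I|}\le(3\mu/\varepsilon)^m$. Therefore
\[\sum_{i\ge1}\varepsilon_i=\int_0^\mu|\{i:\varepsilon_i>\varepsilon\}|\,d\varepsilon
\le m\int_0^\mu\log_2\frac{3\mu}{\varepsilon}\,d\varepsilon
=m\mu\left(\log_23+\frac1{\ln2}\right)\le4m\mu.\]
\end{proof}

\subsection*{Caps}

A small perturbation of a linear function is controlled on a whole convex set by its behavior on one cap.

\begin{lem}\label{lem:tilt}
Let $R\subseteq\R^m$ be a polyhedron containing the origin, and let $c\in\R^m$. Assume that $W=\{y\in R:cy\ge0\}$ is bounded and that $d=h_R(c)>0$. Let $\|\cdot\|$ satisfy Lemma~\ref{lem:norm}(a) for $W$. If $a=\lambda c+e$ with $\lambda d\ge\|e\|$, then
\[ay\le\lambda\max\{cy,0\}+\|e\|\quad(y\in R),\qquad ay\ge\lambda cy-\|e\|\quad(y\in W).\]
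\end{lem}

\begin{proof}
Since $0\in W$, we have $|ey|\le\|e\|$ on $W$, which gives both inequalities there. Now let $y\in R$ with $cy=-\tau d$ and $\tau>0$. Take $z\in W$ with $cz=d$. Then $y'=(y+\tau z)/(1+\tau)$ lies in $W$, and $y=y'+\tau(y'-z)$. So $ey\le(1+\tau)\|e\|$, and $ay\le-\tau\lambda d+(1+\tau)\|e\|\le\|e\|$.
\end{proof}

\section{Deriving a single inequality}\label{sec:empty}

Let $s$ be the least integer $s\ge3$ such that
\begin{equation}\label{eq:s}
s\ge40\,n\omega\ln s.
\end{equation}
Then $s>100$ and $s=O(n\omega\log(2n))=O(n^2\log^3(2n))$. We show that a valid inequality that is far from the integer points moves by a definite amount in $s^2$ rounds. The vector $c$ below need not be primitive.

\begin{Prop}\label{prop:push}
Let $Q\subseteq\R^n$ be a rational polyhedron and let $cx\le\delta$ be valid for $Q$, where $c\in\Z^n\sm\{0\}$. If $cz<\delta-s$ for all $z\in Q\cap\Z^n$, then $cx<\delta-n\omega$ for all $x\in Q^{(s^2)}$.
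\end{Prop}

\begin{proof}
Starting from a counterexample $x$, we walk backwards through the closures and make more and more coordinates integer. The steps are as follows: (a) we define a family of integer affine functions that measure progress; (b) we show that their value can be lowered unless the current coordinates are integer; (c) in the latter case we add a coordinate at a small cost; (d) we count the moves.

\medskip

\noindent{\bf (a) Admissible functions.} A \emph{flag} of length $j\ge1$ consists of vectors $u^1,\dots,u^j$ that are part of a basis of $\Z^n$, and of affine functions $a_1,\dots,a_j$ on $\R^n$ that are nonnegative on $Q$, such that:
\begin{itemize}
\item $a_1(y)=\delta-cy$, and $-c$ is a positive integer multiple of $u^1$;
\item for $i\ge2$, $a_i(y)-u^iy$ is an affine function of $u^1y,\dots,u^{i-1}y$.
\end{itemize}
This system is triangular with positive integers on the diagonal. Choosing $e_i,e_{i-1},\dots,e_1$ in this order, we obtain the following rounding property.
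\begin{itemize}
\item[(R)] If $f$ is an affine function of $u^1y,\dots,u^iy$, there are $e_1,\dots,e_i\in[0,1)$ such that the linear part of $f+\sum_{h\le i}e_ha_h$ is an integer combination of $u^1,\dots,u^i$.
\end{itemize}
Let $b^1=u^1$. For $i\ge2$, apply (R) to $a_i(y)-u^iy$ and let $b^i$ be the linear part of $a_i+\sum_{h<i}e_ha_h$. The vectors $b^1,\dots,b^j$ generate the same lattice as $u^1,\dots,u^j$, and each $b=b^i$ satisfies
\begin{equation}\label{eq:b}
by=\eta+\sum_{h=1}^je_ha_h(y)\qquad\mbox{for some }\eta\in\R,\ e\in[0,1]^j.
\end{equation}

For $\gamma\in\R^j$ put $\beta(\gamma)=s^2\sum_{h=1}^j\exp(-\gamma_h/s)$. An affine function $\ell$ on $\R^n$ is \emph{admissible} for the flag if its coefficients, including the constant term, are integers, and
\[\ell=\gamma_0+\sum_{h=1}^j\gamma_ha_h\qquad\mbox{with }\gamma=(\gamma_1,\dots,\gamma_j)\ge0\mbox{ and }\gamma_0\ge\beta(\gamma).\]
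A \emph{state} consists of a flag, an admissible function $\ell$, integers $t\ge0$ and $k$, and a point $x\in Q^{(t)}$, such that $\ell(x)\le k\le s^2/10$. In a state we have $0<\beta(\gamma)\le\ell(x)$, so $\exp(-\gamma_h/s)\le1/10$ for every $h\ge1$. It follows that
\begin{equation}\label{eq:state}
k>0,\qquad\beta(\gamma)\le\frac{s^2}{10},\qquad\gamma_1,\dots,\gamma_j\ge2s,\qquad\sum_{h=1}^ja_h(x)\le\frac s{20}.
\end{equation}

\noindent{\bf (b) Lowering the value.}

\begin{cl}\label{cl:down}
Suppose that in a state $t\ge2$ and $u^ix\notin\Z$ for some $i\le j$. Then there is a state with the same flag and with $(t,k)$ replaced by $(t-2,k-1)$.
\end{cl}

\begin{cpf}
Suppose not. Then every admissible function has minimum greater than $k-1$ on the polyhedron $Q^{(t-2)}$. By a CG inequality, it is at least $k$ on $Q^{(t-1)}$. Thus $F=\{y\in Q^{(t-1)}:\ell(y)=k\}$ is a face of $Q^{(t-1)}$ containing $x$, and $x\in F'$ by Lemma~\ref{lem:face}.

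Let $b$ be one of $b^1,\dots,b^j$, written as in~\eqref{eq:b}, and define
\[q_\pm=\lceil\beta(\gamma\pm3e)-\gamma_0\mp3\eta\rceil,\qquad\ell_\pm(y)=\ell(y)\pm3by+q_\pm.\]
By~\eqref{eq:state} we have $\gamma\pm3e\ge0$, so $\ell_+$ and $\ell_-$ are admissible. Since $2\cosh\xi-2\le\frac{10}9\xi^2$ for $|\xi|\le1$,
\[q_++q_-<\beta(\gamma+3e)+\beta(\gamma-3e)-2\beta(\gamma)+2\le\frac{10}{s^2}\,\beta(\gamma)+2\le3.\]
On $F$ we have $\ell_\pm\ge k=\ell$, that is, $-q_+/3\le by\le q_-/3$. This interval has length less than $1$. The point $x\in F'$ satisfies $\lceil-q_+/3\rceil\le bx\le\lfloor q_-/3\rfloor$, so the two bounds coincide and $bx\in\Z$. Hence $b^1x,\dots,b^jx$ are integers. Then so are $u^1x,\dots,u^jx$, a contradiction.
\end{cpf}

\noindent{\bf (c) Extending the flag.} Put $\Gamma=\lceil s\ln s\rceil$ and $B=2\omega s\ln s$. Since $s>100$ and $\omega\ge1$,
\begin{equation}\label{eq:B}
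s^2\exp(-\Gamma/s)\le s\qquad\mbox{and}\qquad\omega\Gamma+\frac s{20}+s+2\le B.
\end{equation}

\begin{cl}\label{cl:extend}
Suppose that in a state $u^ix\in\Z$ for all $i\le j$. Then $j<n$, and there is a flag of length $j+1$ with an admissible function $\ell^+$ such that $\lceil\ell^+(x)\rceil\le k+B$.
\end{cl}

\begin{cpf}
Let $S=\{y\in Q:u^iy=u^ix\mbox{ for }i\le j\}$. By~\eqref{eq:state}, every $y\in S$ satisfies $\delta-cy=a_1(x)\le s/20$, so $S$ has no integer point. In particular $j<n$, as otherwise $x$ would be integer.

Complete $u^1,\dots,u^j$ to a basis of $\Z^n$. The last $n-j$ of the resulting coordinates identify $S$ with a non-empty rational polyhedron in $\R^{n-j}$ without integer points. By Theorem~\ref{th:flat}, there is $u^{j+1}$ such that $u^1,\dots,u^{j+1}$ are part of a basis of $\Z^n$ and $S$ has width at most $\omega$ along $u^{j+1}$. By linear programming duality, there are $\nu_1,\dots,\nu_j\in\R$ such that
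\[a_{j+1}(y)=u^{j+1}y-\min_{z\in S}u^{j+1}z+\sum_{i=1}^j\nu_i\,(u^iy-u^ix)\]
is nonnegative on the whole of $Q$. This extends the flag, and $a_{j+1}(x)\le\omega$.

As $\Gamma$ is an integer, (R) gives $e_1,\dots,e_j\in[0,1)$ and $\eta\in[s,s+1)$ such that
\[\ell^+=\ell+\Gamma a_{j+1}+\sum_{h=1}^je_ha_h+\eta\]
has integer coefficients and integer constant term. The old terms of $\beta$ do not increase, and the new term is at most $s\le\eta$ by~\eqref{eq:B}. So $\ell^+$ is admissible. Finally, \eqref{eq:state} and~\eqref{eq:B} give $\ell^+(x)\le k+\omega\Gamma+s/20+s+1\le k+B-1$.
\end{cpf}

\noindent{\bf (d) Counting the moves.} Suppose that some $x\in Q^{(s^2)}$ has $a_1(x)\le n\omega$. Take the flag of length $1$ and $\ell=\Gamma a_1+\eta$, where $\eta\in[s,s+1)$ makes the constant term an integer. By~\eqref{eq:B}, $\ell$ is admissible and $k=\lceil\ell(x)\rceil\le nB$. By~\eqref{eq:s}, $2nB\le s^2/10$. So we have a state with $t=s^2$.

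Apply Claims~\ref{cl:down} and~\ref{cl:extend} repeatedly, where after Claim~\ref{cl:extend} we keep $x$ and $t$ and replace $k$ by $\lceil\ell^+(x)\rceil$. Claim~\ref{cl:extend} is used at most $n-1$ times. Hence $k$ stays below $2nB\le s^2/10$, and each move produces a state. Since $k$ stays positive, Claim~\ref{cl:down} is used at most $s^2/10$ times, so $t$ never drops below $4s^2/5\ge2$. Thus a further move is always possible, although the number of moves is bounded. This is a contradiction.
\end{proof}

\noindent\emph{Proof of Theorem~\ref{th:empty}.} Assume $Q\ne\emptyset$. By Theorem~\ref{th:flat}, there are $c\in\Z^n\sm\{0\}$ and $\delta$ such that $\delta-\omega\le cx\le\delta$ on $Q$. Proposition~\ref{prop:push} then gives $Q^{(s^2)}=\emptyset$.\hspace*{\stretch{1}}$\Box$

\medskip

The next lemma is a polynomial version of~\cite[Lemma 9]{aff}.

\begin{lem}\label{lem:gap}
Let $Q\subseteq\R^n$ be a rational polyhedron with $P=Q_I\ne\emptyset$. Let $c\in\Z^n$ and $g\ge0$ satisfy $h_Q(c)\le h_P(c)+g<+\infty$. Then $cx\le h_P(c)$ is valid after $\tO(n^2g+n^4)$ rounds.
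\end{lem}

\begin{proof}
Assume $c\ne0$. We group the rounds into phases of $s^2$ rounds. Let $R$ be the closure at the start of a phase and let $\bar g=h_R(c)-h_P(c)$.

If $\bar g>s$, then by Proposition~\ref{prop:push} the phase lowers $\bar g$ by at least $n\omega$. As $s\ge n\omega$, there are at most $g/(n\omega)$ such phases.

If $1\le\bar g\le s$, let $q=\lfloor s/\bar g\rfloor+1$, so that $s<q\bar g\le2s$. Proposition~\ref{prop:push}, applied to $qc$, shows that the phase lowers $\bar g$ by at least $n\omega/q\ge\bar g\,n\omega/(2s)$. So there are at most $1+2s\ln s/(n\omega)$ such phases.

Once $\bar g<1$, one more round suffices, since $h_P(c)\in\Z$. The bound follows from $s/(n\omega)=\tO(1)$ and $s=\tO(n^2)$.
\end{proof}

\section{Geometric characterization of the CG rank}\label{sec:main}

This section proves Theorem~\ref{th:main}. We first show that a point is cut off quickly if all the caps that separate it from the integer hull have small lattice diameter. Then we reduce the general case to this one by projecting.

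\subsection{Caps of small lattice diameter}

\begin{Prop}\label{prop:cap}
For $M\ge n$ there is an integer $T=T(n,M)=\tO(n^4M)$ with the following property. Let $Q\subseteq\R^n$ be a rational polyhedron with $P=Q_I\ne\emptyset$, let $\pi:\R^n\to\R^m$ be a lattice projection, and let $x\in\pi(Q)\sm\pi(P)$. Suppose that, for every $c\in\Z^m$ with $cx>h_{\pi(P)}(c)$, the cap
\[W_c=\{y\in\pi(Q):cy\ge h_{\pi(P)}(c)\}\]
has lattice diameter at most $M$. Then $x\notin\pi(Q^{(T)})$.
\end{Prop}

\begin{proof}
Write $\bar P=\pi(P)$ and $\bar Q=\pi(Q)$. The caps in the statement are rational polyhedra of finite lattice diameter, hence polytopes.

If $x\notin\aff(\bar P)$, let $G=\bar P$. Otherwise, let $G$ be a facet of $\bar P$ whose inequality is violated by $x$. After an integer translation we may assume $0\in G$. Let $V$ be the linear hull of $G$. In both cases $x\notin V$ and $\bar P\subseteq V+\cone(-x)$. So every $c$ orthogonal to $V$ with $cx>0$ satisfies $h_{\bar P}(c)=0$.

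In step (a) we choose such a $c$ with $h_{\bar Q}(c)$ at most exponentially large. In step (b) we derive $cy\le0$ through a chain of approximations.

\medskip

\noindent{\bf (a) Choice of $c$.} Let $D=(nM)^n$. We find $c\in\Z^m$ such that
\begin{equation}\label{eq:c}
cx>0=h_{\bar P}(c)\qquad\mbox{and}\qquad h_{\bar Q}(c)\le4\omega D.
\end{equation}
Let $\rho:\R^m\to\R^{m'}$ be a lattice projection with kernel $V$. Take any $c^0\in\Z^{m'}$ with $c^0\rho(x)>0$. The cap $W^0=\{y\in\bar Q:c^0\rho(y)\ge0\}$ contains $G$ and has lattice diameter at most $M$.

We show that $\rho(W^0)$ has lattice diameter at most $D$. Let $y,y'\in W^0$ satisfy $\rho(y-y')=tv$, with $v$ primitive and $t>0$. Let $k=\dim V$, and let $z^1,\dots,z^k$ be linearly independent integer points of $G$. The cross-polytope $C=\conv\{\pm z^1,\dots,\pm z^k,\pm(y-y')\}$ is contained in $W^0-W^0$. It lies in the $(k+1)$-dimensional space $\rho^{-1}(\lin v)$, and its volume, normalized by the integer lattice of this space, is at least $2^{k+1}t/(k+1)!$. For every $M'>M$, the set $C/M'$ has no non-zero integer point. Minkowski's Convex Body Theorem therefore gives $t\le(k+1)!\,M^{k+1}\le D$.

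Let $\|\cdot\|$ be the norm given by Lemma~\ref{lem:norm} for $\rho(W^0)=\{y\in\rho(\bar Q):c^0y\ge0\}$ and $D$. Put $d_0=h_{\rho(\bar Q)}(c^0)>0$ and $\lambda=2\omega D/d_0$. Let $e^0$ maximize $e\,\rho(x)$ subject to $\|e\|\le\omega D$, and take $c'\in\Z^{m'}$ within distance $\omega D$ of $\lambda c^0+e^0$. Then $e=c'-\lambda c^0$ satisfies $\|e\|\le2\omega D=\lambda d_0$, and $e\,\rho(x)\ge0$ by the choice of $e^0$. Hence $c'\rho(x)>0$, and Lemma~\ref{lem:tilt} gives $h_{\rho(\bar Q)}(c')\le4\omega D$. The vector $c$ defined by $cy=c'\rho(y)$ satisfies~\eqref{eq:c}.

\medskip

\noindent{\bf (b) Deriving $cy\le0$.} Put $d=h_{\bar Q}(c)>0$ and $\mu=\omega M$. From now on, $\|\cdot\|$ is the norm given by Lemma~\ref{lem:norm} for $W_c$ and $M$. Let $N\ge0$ be the least integer with $3^{-N}d\le6\mu$. By~\eqref{eq:c} and $M\ge n$,
\[N+1=O(n\log(2nM))=\tO(M).\]
For $1\le i\le N$, let $a^i\in\Z^m$ and $\lambda_i$ attain the minimum $\varepsilon_i$ in Lemma~\ref{lem:scales}. Put $a^0=c$, $\lambda_0=1$ and $\varepsilon_0=0$. Then $\lambda_Nd\le9\mu$, and for $1\le i\le N$ we have $\lambda_{i-1}\le9\lambda_i$ and $\lambda_id\ge\mu\ge\varepsilon_i$.

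So Lemma~\ref{lem:tilt} applies to $\bar Q$ and each $a^i$. For every $t$, the set $R=\pi(Q^{(t)})$ satisfies $0\in\bar P\subseteq R\subseteq\bar Q$, and the first inequality of that lemma gives
\begin{equation}\label{eq:one}
0\le h_{\bar P}(a^i)\le\varepsilon_i\qquad\mbox{and}\qquad h_R(a^i)-h_{\bar P}(a^i)\le\lambda_ih_R(c)+\varepsilon_i.
\end{equation}
The second inequality, applied to the points of $R\cap W_c$, then shows that
\begin{equation}\label{eq:two}
h_R(a^i)=h_{\bar P}(a^i)\quad\mbox{implies}\quad h_R(c)\le2\varepsilon_i/\lambda_i.
\end{equation}

We derive the inequalities $a^i\pi(z)\le h_{\bar P}(a^i)$ in $\R^n$ one after the other, for $i=N,N-1,\dots,0$, using Lemma~\ref{lem:gap}. By~\eqref{eq:one}, the first one is violated on $Q$ by at most $g_N=9\mu+\varepsilon_N$. Once the inequality of index $i\ge1$ is valid, \eqref{eq:one} and~\eqref{eq:two} show that the next one is violated by at most $g_{i-1}=18\varepsilon_i+\varepsilon_{i-1}$. By Lemma~\ref{lem:scales},
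\[\sum_{i=0}^Ng_i\le9\mu+19\sum_{i\ge1}\varepsilon_i\le85\,n\mu=\tO(n^2M).\]
The total number of rounds is thus $\tO\bigl(n^2\sum_ig_i+(N+1)n^4\bigr)=\tO(n^4M)$. After these rounds $c\,\pi(z)\le0$ is valid, whereas $cx>0$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}(ii)}

The lower bound is Lemma~\ref{lem:lower}, which also shows that $\sigma(Q)$ is finite. For the upper bound, by Theorem~\ref{th:empty} we may assume $P=Q_I\ne\emptyset$. Put $M=n(\sigma(Q)+1)$, and let $T=T(n,M)$ be as in Proposition~\ref{prop:cap}.

For $0\le j\le n$, a \emph{$j$-block} is a non-empty polytope $X\subseteq Q\sm P$ that lies in a translate of a $j$-dimensional rational linear space $L$ and satisfies
\begin{equation}\label{eq:block}
jX+M(L\cap\Z^n)=jX+L.
\end{equation}
The $0$-blocks are exactly the single points of $Q\sm P$. For $j\ge1$, condition~\eqref{eq:block} says that the translates of $X$ by the lattice $\frac Mj(L\cap\Z^n)$ cover the affine space $X+L$.

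\begin{cl}\label{cl:miss}
If $X$ is a $j$-block with linear space $L$, then $(X+L)\cap P=\emptyset$. In particular, there is no $n$-block.
\end{cl}

\begin{cpf}
This is clear for $j=0$. Let $j\ge1$ and suppose that $X+L$ meets $P$. As $X$ is compact and disjoint from $P$, some $c\in\R^n$ satisfies $cx>h_P(c)$ for all $x\in X$. Let $p$ maximize $c$ over the polyhedron $P\cap(X+L)$. By~\eqref{eq:block}, there is $v\in L\cap\Z^n$ with $p+\frac Mjv\in X$, and then $cv>0$. The points $p+\tau v$, $\tau>0$, lie in $X+L$ and have a larger value than $p$, so they are not in $P$. Thus $Q$ contains a spike of lattice length at least $M/j>\sigma(Q)$, a contradiction.
\end{cpf}

\begin{cl}\label{cl:step}
Let $0\le j<n$. If $R=Q^{(t)}$ contains no $(j+1)$-block, then $R^{(T)}$ contains no $j$-block.
\end{cl}

\begin{cpf}
Suppose that $X\subseteq R^{(T)}$ is a $j$-block with linear space $L$. Let $\pi$ be a lattice projection with kernel $L$. Then $\pi(X)$ is a single point $x\in\pi(R^{(T)})$, and $x\notin\pi(P)$ by Claim~\ref{cl:miss}. By Proposition~\ref{prop:cap} applied to $R$, there is an integer vector $c$ with $cx>h_{\pi(P)}(c)$ such that $\{y\in\pi(R):cy\ge h_{\pi(P)}(c)\}$ contains a segment of lattice length greater than $M$.

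Shrinking this segment towards $x$, we obtain a segment $[y,y+Mv]\subseteq\pi(R)$, with $v$ primitive, on which $c$ is strictly larger than $h_{\pi(P)}(c)$. Lift it to a segment $S\subseteq R$, and define
\[X^+=\frac j{j+1}X+\frac1{j+1}S,\qquad L^+=\pi^{-1}(\lin v).\]
The polytope $X^+$ lies in $R$ and in a translate of the $(j+1)$-dimensional rational space $L^+$. It is disjoint from $P$, because $c\,\pi(z)>h_{\pi(P)}(c)$ for all $z\in X\cup S$.

Since $\pi(L^+\cap\Z^n)=\Z v$ and $\pi(S)=[y,y+Mv]$, we have $S+L+M(L^+\cap\Z^n)=S+L^+$. Together with~\eqref{eq:block} and $L\subseteq L^+$, this gives
\[jX+S+M(L^+\cap\Z^n)=jX+L+S+M(L^+\cap\Z^n)=jX+S+L^+.\]
As $jX+S=(j+1)X^+$, the set $X^+$ is a $(j+1)$-block in $R$, a contradiction.
\end{cpf}

By the two claims, $Q^{(iT)}$ contains no $(n-i)$-block for $i=0,\dots,n$. For $i=n$ this means $Q^{(nT)}=P$. Hence $r(Q)\le nT=\tO(n^5M)=\tO(n^6)\,(\sigma(Q)+1)$.\hspace*{\stretch{1}}$\Box$

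\subsection{Proof of Theorem~\ref{th:main}(i)}

By part (ii), it suffices to show that $\sigma^*(P)$ is the supremum of $\sigma(Q)$ over the relaxations $Q$ of $P$. A spike $[p,x]$ as in the definition of $\sigma^*(P)$ lies in the relaxation $\conv(P\cup\{x\})+\rec(P)$. This gives one inequality.

Conversely, let a relaxation $Q$ contain a spike $[p,p+tv]$, with $v$ primitive. Take a rational inequality $cx\le\delta$ as in Observation~\ref{obs:spike}. For rational $t'\in(0,t)$, the rational polyhedron $\{p'\in P:cp'=\delta,\ p'+t'v\in Q\}$ contains $p$, so it has a rational point $p'$. Put $x=p'+t'v$. Then $[p',x]$ is a spike and $\conv(P\cup\{x\})+\rec(P)\subseteq Q$. Hence $\sigma^*(P)\ge t'$, and we let $t'$ tend to $t$.\hspace*{\stretch{1}}$\Box$

\section{On polytopes with finite reverse CG rank}\label{sec:finite}

In~\cite[Section 4]{rev}, the reverse CG rank of a polytope with $k\ge1$ integer points in its relative interior is bounded by an unspecified function of $n$ and $k$. We determine how this function grows, and show that only collinear points matter.

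\begin{thm}\label{th:finite}
\begin{enumerate}[\upshape(i)]
\item Let $P\subseteq\R^n$ be a non-empty integral polytope such that $\relint(P+\lin v)$ contains an integer point for every $v\in\Z^n\sm\{0\}$. If no line contains more than $k\ge0$ integer points of $\relint(P)$, then $r^*(P)\le2^{2^{O(n)}}(k+1)$.
\item For all $n\ge2$ and $k\ge1$, there is an integral polytope $P\subseteq\R^n$ with exactly $k$ interior integer points and $r^*(P)\ge2^{2^{n-2}}(k+1)$.
\end{enumerate}
\end{thm}

By the easier direction of the theorem of~\cite{rev}, part (i) covers all non-empty integral polytopes with finite reverse CG rank. For polytopes, it also contains the harder direction of that theorem.

We use a result of Pikhurko~\cite[Theorem 4]{Pik}, as was done in~\cite{aff}: there is $\alpha=2^{2^{O(n)}}$ such that, if an integral polytope $K$ of dimension at most $n$ has an integer point in its relative interior, then it has one such point $w$ with $w+(w-y)/\alpha\in K$ for all $y\in K$. The example in (ii) is adapted from~\cite[Section 5]{aff}.

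\medskip

\noindent\emph{Proof of Theorem~\ref{th:finite}.}
(i). Let $[p,p+tv]$ be a spike as in the definition of $\sigma^*(P)$, with $v$ primitive. Let $\pi$ be a lattice projection with kernel $\lin v$. By hypothesis, $\pi(P)$ has an integer point in its relative interior. Put $\lambda=1/(1+\alpha)$. Pikhurko's theorem gives an integer point $w\in\relint(\pi(P))$ and a point $p'\in P$ such that $q=\lambda p+(1-\lambda)p'$ satisfies $\pi(q)=w$.

The segment $[q,q+\lambda tv]$ lies in $\conv(P\cup\{p+tv\})$ and on the line $\pi^{-1}(w)$. So it contains at least $\lfloor\lambda t\rfloor$ integer points, all of them in $P$. The line meets $\relint(P)$, hence at most two of these points are outside $\relint(P)$. Thus $\lfloor\lambda t\rfloor\le k+2$, and $\sigma^*(P)\le(1+\alpha)(k+3)$. Now apply Theorem~\ref{th:main}.

\smallskip

\noindent(ii). Let $t_1=2$ and $t_{i+1}=t_i(t_i-1)+1$, and put $\tau=t_n-1$. By induction, $\tau\ge2^{2^{n-2}}$ and $\sum_{i<n}1/t_i=1-1/\tau$. Since $t_i\le\tau$ for $i<n$, the all-one vector $\mathbf1$ is the only interior integer point of the simplex
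\[K=\{y\in\R^{n-1}:y\ge0,\ b(y)\ge0\},\qquad\mbox{where }b(y)=1-\sum_{i<n}y_i/t_i.\]
Let $P$ be the pyramid with base $K\times\{0\}$ and apex $(\mathbf1,k+1)$. Its interior integer points are $(\mathbf1,1),\dots,(\mathbf1,k)$.

Put $H=(k+\frac32)\tau$. For a small rational $\varepsilon>0$, let $Q$ be the pyramid with the same base and apex $(\varepsilon\mathbf1,H)$. The points of $Q$ above the base lie over the interior of $K$, so the integer ones lie over $\mathbf1$. The height of $Q$ over $\mathbf1$ is $Hb(\mathbf1)/b(\varepsilon\mathbf1)$, which tends to $k+\frac32$ as $\varepsilon\to0$. Hence $Q$ is a relaxation of $P$ for small $\varepsilon$. The height of $P$ over $\varepsilon\mathbf1$ is at most $\varepsilon(k+1)$. So $Q$ contains a vertical spike of lattice length at least $H-\varepsilon(k+1)\ge(k+1)\tau$, and Lemma~\ref{lem:lower} applies.\hspace*{\stretch{1}}$\Box$

\section{Extensions}\label{sec:ext}

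\subsection{On relaxations with bounded subdeterminants}

Cook et al.~\cite{CGST} bounded the rank of $\{x:Ax\le b\}$ in terms of $n$ and the largest subdeterminant $\Delta$ of $A$. Their bound is exponential in $n$, and the exponent of $\Delta$ grows with $n$. We obtain a bound that is polynomial in $n$ and linear in $\Delta$.

\begin{thm}\label{th:delta}
Let $Q=\{x\in\R^n:Ax\le b\}$, where $b$ is rational and $A$ is an integer matrix whose square submatrices have determinant at most $\Delta\ge1$ in absolute value. Then $\sigma(Q)\le n\Delta+1$, and therefore $r(Q)=\tO(n^7\Delta)$.
\end{thm}

\begin{proof}
Let $[p,p+tv]\subseteq Q$ be a spike of $Q_I$, with $v$ primitive and $t>1$. Take $cx\le\delta$ as in Observation~\ref{obs:spike}. Choose a box such that $p$ is a convex combination of the finite set $Z$ of integer points of $Q$ in the box. Among these convex combinations $p=\sum_{z\in Z}w_zz$, take one that minimizes $\sum_zw_z\|z\|_2^2$.

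Let $z\ne z'$ have positive weight, and let $\hat A$ consist of the rows of $A$ and of the identity matrix. Consider the pointed cone of the vectors $g$ such that, for each row $a$ of $\hat A$, the number $ag$ is zero or has the sign of $a(z'-z)$. By Cramer's rule, its extreme rays have integer generators $g$ with $\|\hat Ag\|_\infty\le\Delta$. By Carath\'eodory's theorem, $z'-z=\sum_i\lambda_ig^i$ with at most $n$ such generators and $\lambda_i\ge0$.

Suppose that $\lambda_i>1$ for some $i$, and put $g=g^i$. For each row $a$ of $\hat A$, both $a(z+g)$ and $a(z'-g)$ lie between $az$ and $az'$. So $z+g$ and $z'-g$ belong to $Z$. Moreover,
\[\|z\|_2^2+\|z'\|_2^2-\|z+g\|_2^2-\|z'-g\|_2^2=2g(z'-z-g)\ge2(\lambda_i-1)\|g\|_2^2>0.\]
Moving an equal small weight from $z$ to $z+g$ and from $z'$ to $z'-g$ contradicts the choice of $w$. So all $\lambda_i\le1$, and $\|A(z'-z)\|_\infty\le n\Delta$.

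Fix $z$ of positive weight. Averaging over $z'$ gives $\|A(z-p)\|_\infty\le n\Delta$. Since $cz=\delta$ and $cv>0$, the integer point $z+v$ is not in $Q$. So it violates a row $ax\le\beta$ of the system, and then $av\ge1$. From $a(p+tv)\le\beta<a(z+v)$ we get $t-1\le(t-1)\,av<a(z-p)\le n\Delta$.
\end{proof}

Linear growth in $\Delta$ is necessary. The classical triangle $\conv\{(0,0),(0,1),(t,1/2)\}$, with $t$ a positive integer, has a description with $\Delta=4t$ and a spike of lattice length $t$.

\subsection{Algorithmic issues}

\begin{Prop}
For fixed $n$, given a rational polyhedron $Q=\{x\in\R^n:Ax\le b\}$, one can compute in polynomial time an integer $t\ge0$ with $t\le r(Q)\le\kappa(n)(t+2)$.
\end{Prop}

\begin{proof}
In fixed dimension, an inequality description of $Q_I$ with integer coefficients can be computed in polynomial time~\cite{Har}. If $Q_I=\emptyset$, return $0$. Otherwise, let $t\ge1$ be an integer. By Observation~\ref{obs:spike}, $Q$ contains a spike of lattice length at least $t$ if and only if, for one of the inequalities $cx\le\delta$ of this description, the system
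\[p\in Q_I,\qquad cp=\delta,\qquad cv\ge1,\qquad p+tv\in Q,\qquad v\in\Z^n\]
has a solution $(p,v)$. This can be decided in polynomial time by Lenstra's algorithm~\cite{Len}. Binary search in the range given by Theorem~\ref{th:delta} finds the largest such $t$, and we take $t=0$ if there is none. Then $t\le\sigma(Q)\le t+1$, and Theorem~\ref{th:main} applies.
\end{proof}

\subsection{On the exponents}

The best factor in Theorem~\ref{th:main}(ii) lies between $\Omega(n^2)$, by~\cite{RoSa}, and $\tO(n^6)$. The largest rank of a rational polyhedron in $\R^n$ without integer points lies between $n$, by~\cite{CCH}, and $\tO(n^4)$. We leave both exponents open.

\end{document}
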